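\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\La}{\Lambda}
\renewcommand{\phi}{\varphi}

\title{Localization of random gradient states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study gradient interfaces on $\Z^d$, with integer or real heights, in two i.i.d.\ environments. In model A a random field acts on the heights, and in model B it acts on their gradients. A gradient Gibbs measure is called localized if it is the gradient of an infinite-volume Gibbs measure for the heights. Without disorder, localization is conjectured to hold in $d\ge3$ for convex potentials at every tilt.

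We prove the disordered form of this conjecture. In model A with $d\ge3$, every shift-covariant gradient Gibbs measure satisfying a moment condition is localized. This holds at every tilt and temperature, for any nondegenerate field of finite variance, and without convexity. The same is true in model B for Gaussian fields and $d\ge5$. For Gaussian fields we also give an explicit bound on the thermal variance, which the harmonic crystal attains in model A. As an application, proper $3$-colourings of $\Z^d$ with Gaussian bond weights of any strength break their cyclic symmetry when $d\ge5$.
\end{abstract}

\section{Introduction}

\subsection{The setup}
An effective interface is the graph of a function $\phi:\Z^d\to E$, where $E=\Z$ or $E=\R$. Its energy is unchanged, up to a constant, when the whole graph is moved vertically. The basic question is whether this symmetry is broken in infinite volume. We answer it for interfaces in a quenched random field.

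A bond is a pair $b=(x,x+e_i)$, and $\nabla\phi(b)=\phi(x+e_i)-\phi(x)$. For a finite set $\La\subset\Z^d$, let $\partial\La$ be its outer vertex boundary and $\La^*$ the set of bonds with an endpoint in $\La$. The potential is a function $V:E\to[0,\infty]$ with
\begin{equation}\label{V1}
V(s)/|s|\to\infty\qquad\text{as }|s|\to\infty .
\end{equation}
If $E=\Z$, nothing else is assumed. If $E=\R$, we also assume that $V$ is finite and continuous, and that
\begin{equation}\label{V2}
V(s+t)\le C(1+V(s))\qquad\text{for }s\in\R,\ |t|\le1 .
\end{equation}
The potential need not be even or convex. For $E=\Z$ this includes the discrete Gaussian model, Lipschitz functions and graph homomorphisms. The temperature is absorbed in $V$ and in the field.

The two models have the following Hamiltonians.
\begin{itemize}
\item[(A)] The field is indexed by $I=\Z^d$, and
\[
H_\La[\xi](\phi)=\sum_{b\in\La^*}V(\nabla\phi(b))-\sum_{x\in\La}\xi(x)\phi(x).
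\]
\item[(B)] The field is indexed by the set $I$ of bonds, and
\[
H_\La[\xi](\phi)=\sum_{b\in\La^*}V(\nabla\phi(b))-\sum_{b\in\La^*}\xi(b)\nabla\phi(b).
\]
\end{itemize}
In both cases the variables $(\xi(i))_{i\in I}$ are i.i.d., with mean zero and variance $\lambda^2\in(0,\infty)$. Their law is $\PP$, with expectation $\EE$.

\subsection{Gibbs measures and gradient Gibbs measures}

\subsubsection{$\phi$-Gibbs measures}
Call $\psi\in E^{\Z^d}$ \emph{feasible} if $V(\nabla\psi(b))<\infty$ for all $b$. All measures below are carried by feasible configurations. The finite-volume measure is
\[
\nu_\La^\psi[\xi](d\phi)=\frac1{Z_\La^\psi[\xi]}\,e^{-H_\La[\xi](\phi)}\prod_{x\in\La}d\phi(x)\prod_{x\notin\La}\delta_{\psi(x)}(d\phi(x)),
\]
where $d\phi(x)$ is counting or Lebesgue measure. By \eqref{V1} and dominated convergence, $Z_\La^\psi[\xi]\in(0,\infty)$, and $\nu_\La^\psi[\xi]$ is weakly continuous in $(\xi,\psi)$.

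\begin{defn}
A probability measure on $E^{\Z^d}$ is a \emph{$\phi$-Gibbs measure} for $\xi$ if, for each finite $\La$, its conditional law given $\phi|_{\La^c}$ is $\nu_\La^\phi[\xi]$.
\end{defn}

\subsubsection{$\nabla\phi$-Gibbs measures}
We identify a gradient configuration $\nabla\phi$ with the function $\phi$ modulo constants. Let $\cT_\La$ be the $\sigma$-field generated by the differences $\phi(x)-\phi(y)$ with $x,y\notin\La$.

\begin{defn}
A probability measure $\mu$ on gradient configurations is a \emph{$\nabla\phi$-Gibbs measure} for $\xi$ if, for each finite $\La$, its conditional law given $\cT_\La$ is the law of the gradient under $\nu_\La^\phi[\xi]$. It is \emph{localized} if it is the law of the gradient under some $\phi$-Gibbs measure for $\xi$.
\end{defn}

Localized measures are called \emph{smooth} in \cite{Sh}.

\begin{defn}
A \emph{random gradient state} is a measurable map $\xi\mapsto\mu[\xi]$ with the following properties.
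\begin{enumerate}
\item[(i)] For $\PP$-a.e.\ $\xi$, the measure $\mu[\xi]$ is a $\nabla\phi$-Gibbs measure for $\xi$.
\item[(ii)] It is shift-covariant: the joint law $\bP=\PP(d\xi)\,\mu[\xi](d\nabla\phi)$ is shift-invariant.
\item[(iii)] For all $b$ we have $\bE(\nabla\phi(b))^2<\infty$, and also $\bE V(\nabla\phi(b))<\infty$ if $E=\R$.
\end{enumerate}
Here $\bE$ is expectation under $\bP$. The \emph{tilt} is the vector $u$ with $u_i=\bE\nabla\phi(0,e_i)$.
\end{defn}

\subsection{Main results}
Consider first the model without disorder. Brascamp, Lieb and Lebowitz \cite{BLL} proved localization in $d\ge3$ for uniformly convex potentials with real heights, and raised the problem of general potentials. Wider classes of real-valued models are treated in \cite{MP,Se,BCS}. Sheffield \cite[Chapter 10]{Sh} conjectured that convex models in $d\ge3$ are localized at every tilt. The tilted integer-valued case is the difficult one; see \cite{AGP} for recent work.

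For model A with smooth potentials, van Enter and K\"ulske \cite{EK} showed that there are no random gradient states in $d=2$. Cotar and K\"ulske \cite{CK} constructed them in $d\ge3$ for a class of possibly nonconvex potentials. For uniformly convex potentials and real heights, the Brascamp--Lieb inequality controls the thermal fluctuations, and much more is known \cite{CK2,DHP,Da}. For the discrete Gaussian model, Dario, Harel and Peled \cite{DHP} proved localization in $d\ge3$ at zero tilt, low temperature and weak disorder.

In $d=3,4$ the harmonic model has no $\phi$-Gibbs measures whose mean heights are bounded in $L^1(\PP)$ \cite[Appendix]{CK}. This concerns the displacement caused by the disorder. It leaves open whether, in a fixed environment, a general interface has bounded fluctuations around its own mean. Our main result is that it does.

\begin{thm}[Model A]\label{thmA}
Let $d\ge3$ and let $\mu$ be a random gradient state. Then $\mu[\xi]$ is localized for $\PP$-almost every $\xi$.
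\end{thm}

The field may be arbitrarily weak or strong, and it may take only two values. For Gaussian fields there is a quantitative version, which also covers model B. Put
\[
\omega(k)=2\sum_{i=1}^d(1-\cos k_i),\qquad
G_p=\int_{[0,\pi]^d}\frac{dk}{\pi^d\,\omega(k)^p},\qquad
\cE=\sum_{i=1}^d\Var_{\PP}\bigl(\mu[\xi](\nabla\phi(0,e_i))\bigr).
\]
Throughout, $p=1$ in model A and $p=2$ in model B. Note that $G_p<\infty$ exactly when $d>2p$.

\begin{thm}[Gaussian fields]\label{thmG}
Let $\xi$ be Gaussian, with $d\ge3$ in model A and $d\ge5$ in model B. Then every random gradient state is almost surely localized, and
\begin{equation}\label{varbound}
\sup_{\La}\ \bE\,\Var_{\nu_\La^\phi[\xi]}(\phi(0))\le\frac{\sqrt{G_p\,\cE}}{\lambda}.
\end{equation}
\end{thm}

In model A with $E=\R$ and $V(s)=s^2/2$, the usual Gaussian state has $\cE=\lambda^2G_1$. Both sides of \eqref{varbound} then equal $G_1$, so the constant is optimal.

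Call $u\in\R^d$ \emph{attainable} if there is $\psi\in E^{\Z^d}$ for which $\psi(x)-u\cdot x$ and $V(\nabla\psi(b))$ are bounded. For finite $V$, every $u$ is attainable.

\begin{thm}\label{thmE}
Assume the hypotheses of Theorem \ref{thmA} or of Theorem \ref{thmG} on $d$ and $\xi$, and let $V(s)\ge c_1s^2-c_2$ with $c_1>0$. For every attainable $u$ there is a random gradient state with tilt $u$. Consequently, for almost every $\xi$ there is a $\phi$-Gibbs measure whose gradient law is that of this state.
\end{thm}

The results also apply to a frustrated system with finite spins. For a proper colouring $\sigma:\Z^d\to\Z/3\Z$ and $b=(x,x+e_i)$, define $s_b\in\{-1,1\}$ by $s_b\equiv\sigma(x+e_i)-\sigma(x)$. Give $\sigma$ the formal weight $\exp(\sum_b\xi(b)s_b)$.

\begin{cor}\label{cor}
Let $d\ge5$ and let $\xi$ be Gaussian with any variance $\lambda^2>0$. Almost surely, this model has three mutually singular Gibbs measures which are permuted by $\sigma\mapsto\sigma+1$.
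\end{cor}

For uniformly random $3$-colourings, long-range order in sufficiently high dimension was proved in \cite{Pe,GKRS}.

To see why a random field should localize the interface, take model A with a Gaussian field and a deterministic boundary condition. Integration by parts gives
\begin{equation}\label{ibp}
\lambda^2\sum_{x\in\La}\EE\,\Var_{\nu_\La^\psi[\xi]}(\phi(x))
=\EE\sum_{x\in\La}\xi(x)\,\nu_\La^\psi[\xi](\phi(x)).
\end{equation}
Identities of this kind are standard; they underlie the Schwartz--Soffer inequality \cite{SS}, and the overlap on the right is studied for interfaces in \cite{KO}. In $d\ge3$ the $H^{-1}$ norm of $\xi$ has square of order $|\La|$. The right side is therefore $O(|\La|)$ whenever the gradients are bounded in mean square.

This argument does not apply to a given state, whose boundary values depend on the field inside $\La$. Nor does it apply to discrete fields. We replace \eqref{ibp} by an inequality, Proposition \ref{key}, valid for every random gradient state. It says that resampling the field locally cannot raise the expected free energy. The proof resamples in many places at once, and uses the fact that the boundary carries only $o(|\La|)$ information about the field.

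We do not prove the conjecture without disorder, since our bounds are not uniform as $\lambda\to0$. We also leave open model B in $d=3,4$.

Section \ref{sec2} collects facts on tail events, the Laplacian of a box, and couplings. Section \ref{sec3} proves the resampling inequality. Sections \ref{sec4} and \ref{sec5} prove Theorems \ref{thmA} and \ref{thmG}, and Section \ref{sec6} proves Theorem \ref{thmE} and Corollary \ref{cor}. The Appendix shows why covariance is needed.

\section{Preliminary notions}\label{sec2}
Fix a random gradient state. For a finitely supported $\delta:I\to\R$, put
\[
(\delta,\phi)=\sum_x\delta(x)\phi(x)\quad\text{in model A},\qquad
(\delta,\phi)=\sum_b\delta(b)\nabla\phi(b)\quad\text{in model B}.
\]
We call $\delta$ \emph{neutral} if $\sum_x\delta(x)=0$ in model A. In model B every such $\delta$ is neutral. For neutral $\delta$, the quantity $(\delta,\phi)$ depends only on $\nabla\phi$. We also write $(\delta,\xi)=\sum_i\delta(i)\xi(i)$.

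\subsection{Tail events and heights}
Let $\cG_\La=\sigma(\xi)\otimes\cT_\La$ and $\cG=\bigcap_\La\cG_\La$. The $\sigma$-field $\cG$ is preserved by shifts. We write $\langle\,\cdot\,\rangle$ for integration against a regular conditional law of $\nabla\phi$ given $\cG$. By the backward martingale theorem, for bounded $f(\xi,\nabla\phi)$,
\begin{equation}\label{mart}
\nu_\La^\phi[\xi](f)\to\langle f\rangle\qquad\text{almost surely, as cubes $\La$ increase to $\Z^d$.}
\end{equation}
Define
\[
M(x)=\langle\phi(x)-\phi(0)\rangle,\qquad X(x)=\phi(x)-\phi(0)-M(x).
\]
The field $X$ has stationary, square-integrable increments, jointly with $\xi$.

The next lemma is the mechanism behind Sheffield's height offset variables \cite{Sh}.

\begin{lem}\label{lift}
Let $\mu$ be a $\nabla\phi$-Gibbs measure for $\xi$. Let $c$ be an $E$-valued function of $\nabla\phi$, and put $h(x)=c+\phi(x)-\phi(0)$. If $h|_{\La^c}$ is $\cT_\La$-measurable, then the conditional law of $h$ given $h|_{\La^c}$ is $\nu_\La^h[\xi]$.
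\end{lem}

\begin{proof}
The variables $h|_{\La^c}$ generate $\cT_\La$. Given them, $h$ and $\nabla\phi$ determine each other. The kernels $\nu_\La^\psi[\xi]$ commute with adding a constant to $\psi$, so the claim is the Gibbs property of $\mu$.
\end{proof}

\subsection{The Laplacian of a box}
Let $Q_r=\{0,\dots,r-1\}^d$. Its graph Laplacian has an orthonormal basis of eigenfunctions $g_k$, with eigenvalues $\omega(k)$, where $k\in(\pi/r)Q_r$. The function $g_0$ is constant. For $k\ne0$, define a neutral function by
\[
\delta_k=g_k\quad\text{on $Q_r$ in model A},\qquad
\delta_k=\nabla g_k/\omega(k)\quad\text{on the bonds inside $Q_r$ in model B}.
\]
In both models,
\[
(\delta_k,\phi)=\sum_{x\in Q_r}g_k(x)\phi(x),\qquad \|\delta_k\|_2^2=\omega(k)^{1-p}.
\]

\begin{lem}\label{overlap}
If $d>2p$, then
\[
\limsup_{r\to\infty}\ r^{-d}\sum_{k\ne0}\bE\bigl[(\delta_k,\xi)(\delta_k,\phi)\bigr]\le\lambda\sqrt{G_p\,\cE}.
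\]
\end{lem}

\begin{proof}
Let $m(x)=\mu[\xi](\phi(x)-\phi(0))$ and $v_k=\Var_\PP((\delta_k,m))$. The $k$th term is the covariance of $(\delta_k,\xi)$ and $(\delta_k,m)$. It is therefore at most $\lambda\,\omega(k)^{(1-p)/2}v_k^{1/2}$. By Parseval's identity,
\[
\sum_{k\ne0}\omega(k)v_k=\sum_{b\subset Q_r}\Var_\PP(\nabla m(b))\le r^d\cE .
\]
By Cauchy--Schwarz, the expression in the lemma is at most $\lambda\sqrt{\cE}\,(r^{-d}\sum_{k\ne0}\omega(k)^{-p})^{1/2}$. This Riemann sum converges to $G_p$, because the terms with $|k|<\varepsilon$ contribute $O(\varepsilon^{d-2p})$.
\end{proof}

We will use the probability weights
\[
w_r(z)=r^{-2d}\,\#\{(x,y)\in Q_r^2:y-x=z\}.
\]
They satisfy $w_r(z)\le r^{-d}$.

\subsection{Entropy and couplings}
We write $\mathcal H(\cdot\,|\,\cdot)$ for relative entropy and $\Ent$ for Shannon entropy. The following is Marton's inequality \cite{Ma}.

\begin{prop}\label{marton}
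Let $\pi$ be a product of $n$ probability measures on Polish spaces, and let $\rho$ be a probability measure on the product space. There is a coupling of $\rho$ and $\pi$ under which the expected number of unequal coordinates is at most $\sqrt{n\,\mathcal H(\rho\,|\,\pi)/2}$.
\end{prop}

The coupling is built from successive maximal couplings, so it depends measurably on parameters.

\begin{lem}\label{samelaw}
Let $\Phi$ and $\Phi'$ be real random variables with the same law. If $\Phi'-\Phi\ge U$ with $U$ integrable, then $U$ has nonpositive mean.
\end{lem}

\begin{proof}
Let $T_K$ be truncation to $[-K,K]$. The variable $T_K(\Phi')-T_K(\Phi)$ has mean zero and is at least $-|U|$. Apply Fatou's lemma as $K\to\infty$.
\end{proof}

\section{The resampling inequality}\label{sec3}

\begin{defn}
Let $S\subset I$ be finite. A \emph{resampling} on $S$ replaces $\xi|_S$ by a function of $\xi|_S$ and an independent random variable. We require that the new field $\xi'$ again has law $\PP$, and that $\delta=\xi'-\xi$ is neutral.
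\end{defn}

From now on $\bE$ also averages over the independent variable, which is held fixed inside $\langle\,\cdot\,\rangle$.

\begin{prop}\label{key}
For every random gradient state and every resampling,
\begin{equation}\label{keyineq}
\bE\log\bigl\langle e^{(\delta,X)}\bigr\rangle\le-\bE(\delta,\phi).
\end{equation}
\end{prop}

Since $(\delta,X)=(\delta,\phi)-\langle(\delta,\phi)\rangle$, this says that $\bE\log\langle e^{(\delta,\phi)}\rangle\le0$. The Aizenman--Wehr construction \cite{AW} yields particular states with a prescribed response to local changes of the disorder. We assume no such property.

We first prove a version of \eqref{keyineq} for bounded trial densities. Let $B$ be a cube containing $S$ in model A, or all endpoints of the bonds of $S$ in model B.

\begin{lem}\label{trial}
Let $f>0$ be a bounded function of $\xi$, $\xi'|_S$ and $(\nabla\phi(b))_{b\in B^*}$ such that $\nu_B^\phi[\xi](f)=1$. Then
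\[
\bE\bigl[f\,(\delta,\phi)-f\log f\bigr]\le0 .
\]
\end{lem}

\begin{proof}
Let $\La=[-N,N]^d\cap\Z^d$. Choose translates $B_1,\dots,B_n$ of $B$, with $n\ge c|\La|$, such that the sets $B_j\cup\partial B_j$ are disjoint and contained in $\La$. Let $S_j$ be the corresponding translates of $S$. Resample independently on each $S_j$, and call the resulting field $\xi'$. Let $\delta^j$ be the restriction of $\xi'-\xi$ to $S_j$, and let $f_j$ be the translate of $f$. Constants below may depend on $B$, $f$ and the state, but not on $N$.

Fix $y_0\in\partial\La$, and let $\psi=(\phi(y)-\phi(y_0))_{y\in\partial\La}$. By the Gibbs property, the conditional law of the heights in $\La$, normalized in the same way, given $(\xi,\xi',\psi)$ is $\nu:=\nu_\La^\psi[\xi]$.

\smallskip\noindent\emph{Step 1: a coupling.}
Let $W_0$ consist of the values of $\xi$ outside $\bigcup_jS_j$ and, in model A, of the sums $\sum_{x\in S_j}\xi(x)$. Resampling does not change $W_0$. Given $W_0$, the blocks $(\xi|_{S_j})_{j\le n}$ have a product law $\pi$, and resampling preserves $\pi$.

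Put $W=(W_0,\lfloor\psi\rfloor)$. Let $\rho$ and $\rho'$ be the conditional laws, given $W$, of the blocks of $\xi$ and of $\xi'$. The mean of $\mathcal H(\rho\,|\,\pi)$ is the conditional mutual information of the blocks and $\lfloor\psi\rfloor$ given $W_0$. Hence
\[
\bE\,\mathcal H(\rho'\,|\,\pi)\le\bE\,\mathcal H(\rho\,|\,\pi)\le\Ent(\lfloor\psi\rfloor)\le CN^{d-1}\log N=o(n).
\]
The first inequality holds because a Markov kernel decreases relative entropy. The last one holds because $\bE|\psi(y)|\le CN$, and an integer variable of mean absolute value $a$ has entropy at most $C+\log(1+a)$.

Apply Proposition \ref{marton} to $\rho$ and to $\rho'$, and glue the two couplings along $\pi$. On an extended probability space we obtain a field $\xi''$, with the same value of $W_0$, such that $(W,\xi'')$ has the law of $(W,\xi)$ and
\begin{equation}\label{few}
\sum_{j=1}^n\bP(A_j)=o(n),\qquad A_j:=\{\xi''|_{S_j}\ne\xi'|_{S_j}\}.
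\end{equation}
Then sample $\psi''$ so that $(W,\xi'',\psi'')$ has the law of $(W,\xi,\psi)$. In particular $\lfloor\psi''\rfloor=\lfloor\psi\rfloor$. Thus $\psi''=\psi$ if $E=\Z$, and $|\psi''-\psi|\le1$ if $E=\R$.

\smallskip\noindent\emph{Step 2: comparison of partition functions.}
Put $F=\prod_jf_j$. Under $\nu$, the configurations in the $B_j$ are conditionally independent given the remaining heights. So $\nu(F)=1$, and $\nu(Fg)=\nu(f_jg)$ whenever $g$ depends only on the heights in $B_j\cup\partial B_j$. Also $\nu(Fg)=\nu(g)$ if $g$ does not depend on the heights in $\bigcup_jB_j$.

Replacing $(\xi,\psi)$ by $(\xi'',\psi'')$ changes the Hamiltonian by $-(\xi''-\xi,\phi)+R$, where $R$ involves only the bonds between $\La$ and $\partial\La$. If $E=\Z$, then $R=0$. If $E=\R$, then \eqref{V2} bounds $R$ from above by
\[
R_0=C\sum_{b\text{ between }\La\text{ and }\partial\La}\bigl(1+V(\nabla\phi(b))+|\xi(b)|\bigr),
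\]
with the last term omitted in model A. Set $R_0=0$ if $E=\Z$. In both cases $\bE\,\nu(R_0)=O(N^{d-1})=o(n)$.

Jensen's inequality for the probability measure $F\,d\nu$ gives
\begin{align}
\log Z_\La^{\psi''}[\xi'']-\log Z_\La^\psi[\xi]
&\ge\nu\bigl(F\,[(\xi''-\xi,\phi)-R_0-\log F]\bigr)\notag\\
&=\sum_{j=1}^n\nu\bigl(f_j\,(\delta^j,\phi)-f_j\log f_j\bigr)+\sum_{j=1}^n\nu\bigl(f_j\,(\epsilon^j,\phi)\bigr)-\nu(R_0),\label{jensen}
\end{align}
where $\epsilon^j$ is the restriction of $\xi''-\xi'$ to $S_j$.

\smallskip\noindent\emph{Step 3: expectations.}
Each $\epsilon^j$ is neutral and vanishes off $A_j$. Hence
\[
\bigl|\nu(f_j\,(\epsilon^j,\phi))\bigr|\le C\,\mathbf 1_{A_j}\sum_{i\in S_j}\bigl(|\xi'(i)|+|\xi''(i)|\bigr)\sum_{b\subset B_j}\nu(|\nabla\phi(b)|).
\]
All the variables $\xi'(i)$ and $\xi''(i)$ have the same square-integrable law. By \eqref{few} and uniform integrability,
\[
\sum_{j=1}^n\bE\Bigl[\mathbf 1_{A_j}\sum_{i\in S_j}\bigl(\xi'(i)^2+\xi''(i)^2\bigr)\Bigr]=o(n).
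\]
By Cauchy--Schwarz and the second moment of $\nabla\phi$, the second sum in \eqref{jensen} has $L^1$ norm $o(n)$.

By shift-invariance, the first sum in \eqref{jensen} is integrable with mean $n\,\bE[f(\delta,\phi)-f\log f]$. The two logarithms on the left of \eqref{jensen} have the same law. Lemma \ref{samelaw} therefore gives
\[
n\,\bE\bigl[f\,(\delta,\phi)-f\log f\bigr]\le o(n).
\]
Divide by $n$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $U=(\delta,\phi)$, which is integrable, and let $U_K$ be its truncation to $[-K,K]$. Apply Lemma \ref{trial} to $f=e^{U_K}/\nu_B^\phi[\xi](e^{U_K})$. On $\{U<-K\}$ we have $f\le1$, and elsewhere $U_K\le U$. Thus
\[
\bE\log\nu_B^\phi[\xi](e^{U_K})\le\bE\bigl[f\,(U_K-U)\bigr]\le\bE(-U-K)_+ .
\]
Let $B$ increase to $\Z^d$. By \eqref{mart} and $U_K\ge U\wedge K$,
\[
\bE\log\langle e^{U\wedge K}\rangle\le\bE(-U-K)_+ .
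\]
The integrand on the left increases with $K$ and is at least $\langle U\wedge0\rangle$. Monotone convergence gives $\bE\log\langle e^U\rangle\le0$, which is \eqref{keyineq}.
\end{proof}

\section{Model A with a general field}\label{sec4}
In this section we resample by exchanging the field at two sites. Put
\[
D(x,y)=\bigl\langle|X(x)-X(y)|\bigr\rangle .
\]

\begin{lem}\label{liminf}
In model A with $d\ge3$, almost surely $\liminf_{|z|\to\infty}D(0,z)<\infty$.
\end{lem}

\begin{proof}
Exchanging $\xi(x)$ and $\xi(y)$ is a resampling, with
\[
(\delta,\phi)=-(\xi(x)-\xi(y))(\phi(x)-\phi(y)).
\]
Since $e^t\ge2t_+$, every centred variable $U$ satisfies $\langle e^U\rangle\ge\max(1,\langle|U|\rangle)$. Proposition \ref{key} gives
\begin{equation}\label{swap}
a(y-x):=\bE\log_+\bigl(|\xi(x)-\xi(y)|\,D(x,y)\bigr)\le\bE\bigl[(\xi(x)-\xi(y))(\phi(x)-\phi(y))\bigr].
\end{equation}
By Parseval's identity,
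\[
\sum_{x,y\in Q_r}(\xi(x)-\xi(y))(\phi(x)-\phi(y))=2r^d\sum_{k\ne0}(\delta_k,\xi)(\delta_k,\phi).
\]
Averaging \eqref{swap} over $x,y\in Q_r$ and using Lemma \ref{overlap}, we get
\begin{equation}\label{cesaro}
\limsup_{r\to\infty}\sum_zw_r(z)\,a(z)\le2\lambda\sqrt{G_1\cE}<\infty .
\end{equation}

Suppose that the event $A=\{D(0,z)\to\infty\text{ as }|z|\to\infty\}$ has positive probability. The field is nondegenerate, so there are $\varepsilon,c>0$ with $\PP(|\xi(z)-s|\ge\varepsilon)\ge c$ for all $s\in\R$. Approximate $\bP(A\,|\,\xi)$ in $L^1$ by nonnegative functions of finitely many coordinates. This shows that
\[
\liminf_{|z|\to\infty}\bP\bigl(A\cap\{|\xi(0)-\xi(z)|\ge\varepsilon\}\bigr)\ge c\,\bP(A).
\]
It follows that $\liminf_{|z|\to\infty}a(z)\ge c\,\bP(A)\log t$ for every $t>1$. So $a(z)\to\infty$. Since $a\ge0$ and $w_r\le r^{-d}$, this contradicts \eqref{cesaro}.
\end{proof}

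\begin{proof}[Proof of Theorem \ref{thmA}]
Let $K=1+\liminf_{|z|\to\infty}D(0,z)$, which is finite by Lemma \ref{liminf}. Fix an enumeration of $\Z^d$. Let $y_n$ be the first site outside $[-n,n]^d$ with $D(0,y_n)\le K$, and set
\[
h_n(x)=\phi(x)-\phi(y_n)+\lfloor M(y_n)\rfloor .
\]
This is an $E$-valued field with gradient $\nabla\phi$. The variables $K$, $y_n$ and $M(y_n)$ are $\cG$-measurable, and
\[
\langle|h_n(0)|\rangle\le D(0,y_n)+1\le K+1 .
\]
Hence, for almost every $\xi$, all $n$ and all positive integers $t$,
\[
\mu[\xi](|h_n(0)|>t)\le\mu[\xi]\bigl(\min(1,(K+1)/t)\bigr).
\]
The right side tends to zero as $t\to\infty$. The gradient of $h_n$ has law $\mu[\xi]$ for every $n$, so the laws of the fields $h_n$ are tight.

If $\La\subset[-n,n]^d$, then $y_n\notin\La$, and so $h_n|_{\La^c}$ is $\cT_\La$-measurable for fixed $\xi$. By Lemma \ref{lift}, the law of $h_n$ satisfies the Gibbs condition in $\La$. This condition passes to weak limits, because $\nu_\La^\psi[\xi]$ is continuous in $\psi$. Any subsequential limit is a $\phi$-Gibbs measure with gradient law $\mu[\xi]$.
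\end{proof}

\section{Gaussian fields}\label{sec5}
For a Gaussian field we can resample infinitesimally. This gives a one-sided form of \eqref{ibp}, in both models.

\begin{lem}\label{gauss}
If $\xi$ is Gaussian and $g$ is a deterministic neutral function, then
\[
\lambda^2\,\bE(g,X)^2\le\bE\bigl[(g,\xi)(g,\phi)\bigr].
\]
\end{lem}

\begin{proof}
We may assume that $\|g\|_2=1$. Let $\zeta$ be an independent centred Gaussian variable of variance $\lambda^2$. For $0<t<1$, put
\[
\delta=\alpha_tg,\qquad\alpha_t=\bigl(\sqrt{1-t^2}-1\bigr)(g,\xi)+t\zeta .
\]
This is an Ornstein--Uhlenbeck step for the component of $\xi$ along $g$, so it is a resampling. With $U=(g,X)$, Proposition \ref{key} reads
\[
\bE\log\langle e^{\alpha_tU}\rangle\le\bigl(1-\sqrt{1-t^2}\bigr)\,\bE\bigl[(g,\xi)(g,\phi)\bigr].
\]
We have $\langle e^{\alpha_tU}\rangle=1+\langle e^{\alpha_tU}-1-\alpha_tU\rangle$, and the last integrand is nonnegative. Since $\alpha_t/t\to\zeta$, Fatou's lemma gives
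\[
\liminf_{t\downarrow0}t^{-2}\log\langle e^{\alpha_tU}\rangle\ge\tfrac12\zeta^2\langle U^2\rangle .
\]
A second application of Fatou's lemma, now under $\bE$, proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmG}]
Write $v=\sqrt{G_p\cE}/\lambda$. By Parseval's identity and Lemmas \ref{gauss} and \ref{overlap},
\[
r^{-d}\sum_{x\in Q_r}\bE\Bigl(X(x)-r^{-d}\sum_{y\in Q_r}X(y)\Bigr)^2
=r^{-d}\sum_{k\ne0}\bE(\delta_k,X)^2\le v+o(1).
\]
Shift the $x$th term by $-x$, and use $X(0)=0$ and convexity. We find that
\[
Y_r:=-\sum_zw_r(z)X(z)\qquad\text{satisfies}\qquad\bE Y_r^2\le v+o(1).
\]
Let $Y$ be a weak subsequential limit of $Y_r$ in $L^2(\bP)$. Then $\bE Y^2\le v$.

Fix a finite set $\La$ and a site $y\notin\La$. We have
\[
Y_r+\phi(y)-\phi(0)=\sum_zw_r(z)\bigl(\phi(y)-\phi(z)+M(z)\bigr).
\]
The terms with $z\notin\La$ are $\cG_\La$-measurable. The other terms tend to zero in $L^2$, because $w_r\le r^{-d}$. Closed subspaces are weakly closed, so
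\begin{equation}\label{offset}
Y+\phi(y)-\phi(0)\quad\text{is $\cG_\La$-measurable for every }y\notin\La .
\end{equation}
Define
\begin{equation}\label{height}
h(x)=\begin{cases}Y+\phi(x)-\phi(0),&E=\R,\\[2pt]\lfloor Y\rfloor+\phi(x)-\phi(0),&E=\Z.\end{cases}
\end{equation}
By \eqref{offset} and Lemma \ref{lift}, for almost every $\xi$ the law of $h$ under $\mu[\xi]$ is a $\phi$-Gibbs measure. Its gradient law is $\mu[\xi]$. Finally, \eqref{offset} gives
\[
\bE\Var_{\nu_\La^\phi[\xi]}(\phi(0))=\bE\Var(\phi(0)-\phi(y)\,|\,\cG_\La)=\bE\Var(Y\,|\,\cG_\La)\le v.\qedhere
\]
\end{proof}

\section{Existence of states with a given tilt}\label{sec6}
The construction follows Cotar and K\"ulske \cite{CK}: a comparison of partition functions bounds the total energy, and spatial averaging makes the bound local. We give the argument because we need it for integer heights and hard constraints.

\begin{proof}[Proof of Theorem \ref{thmE}]
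Let $\psi$ be as in the definition of an attainable tilt, and let $\La=[-N,N]^d\cap\Z^d$. Write $\phi=\psi+\theta$, with $\theta=0$ outside $\La$. Let $\ell(\theta)$ be $\sum_x\xi(x)\theta(x)$ in model A and $\sum_b\xi(b)\nabla\theta(b)$ in model B. Then
\[
|\ell(\theta)|^2\le R_\La\sum_b(\nabla\theta(b))^2 .
\]
In model B we take $R_\La=\sum_{b\in\La^*}\xi(b)^2$. In model A we take for $R_\La$ the quadratic form of the Dirichlet Green's function of $\La$, evaluated at $\xi$. In both cases $\EE R_\La\le C|\La|$; in model A this uses $d\ge3$.

For $s\in\{\frac12,1\}$, put
\[
\mathcal Z_s=\int\exp\Bigl(-s\sum_{b\in\La^*}V(\nabla\phi(b))+\ell(\theta)\Bigr)\prod_{x\in\La}d\theta(x).
\]
Restrict the integral to $\theta=0$ if $E=\Z$, and to $\theta\in[0,1]^\La$ if $E=\R$. This gives $\EE\log\mathcal Z_1\ge-C|\La|$. The quadratic lower bound on $V$ and Young's inequality give
\[
\mathcal Z_{1/2}\le e^{C|\La|+CR_\La}\int e^{-c\sum_b(\nabla\theta(b))^2}\prod_{x\in\La}d\theta(x)\le e^{C'|\La|+CR_\La}.
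\]
For the last step, keep only the bonds parallel to $e_1$. By Jensen's inequality,
\begin{equation}\label{energy}
\EE\,\nu_\La^\psi[\xi]\Bigl(\sum_{b\in\La^*}V(\nabla\phi(b))\Bigr)\le2\,\EE\log\frac{\mathcal Z_{1/2}}{\mathcal Z_1}\le C|\La|.
\end{equation}

Let $\bP_N$ be the law of $(\xi,\nabla\phi)$ under $\PP(d\xi)\nu_\La^\psi[\xi](d\phi)$, averaged over shifts by $x\in\La$. By \eqref{energy} and the boundedness of $V(\nabla\psi)$, the $\bP_N$-expectation of $V(\nabla\phi(b))$ is bounded uniformly in $N$ and $b$. The same then holds for $(\nabla\phi(b))^2$, and so the measures $\bP_N$ are tight.

Let $\bP$ be a limit point. It is shift-invariant and has first marginal $\PP$. It satisfies the moment conditions by Fatou's lemma. It satisfies the Gibbs conditions because the kernels are continuous in $(\xi,\psi)$, and because any fixed finite set lies in all but a vanishing fraction of the shifted boxes. Its conditional law given $\xi$ is therefore a random gradient state.

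The sum of $\nabla\phi(b)$ over the bonds of $\La^*$ parallel to $e_i$ telescopes to the same sum for $\psi$. The latter is $u_i|\La|+o(|\La|)$. The second moment bound shows that $o(|\La|)$ boundary bonds contribute $o(|\La|)$ in mean, and it also gives uniform integrability. Hence the tilt is $u$. The last assertion follows from Theorems \ref{thmA} and \ref{thmG}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take model B with $E=\Z$, $V(\pm1)=0$ and $V=\infty$ otherwise. The parity function shows that $u=0$ is attainable. Let $\mu$ be a state given by Theorem \ref{thmE}, and let $h$ be the field \eqref{height}.

Reduction modulo $3$ maps feasible height functions onto the proper colourings, with $s_b=\nabla h(b)$. Indeed, four signs around a plaquette whose sum vanishes modulo $3$ have sum zero. Two height functions give the same colouring exactly when they differ by a constant in $3\Z$. The complement of a cube is connected, so the finite-volume kernels of the two models correspond on cubes.

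It follows that the laws of $\sigma=h+j \pmod 3$, for $j=0,1,2$, are Gibbs measures for the colouring model. For fixed $\xi$, the variable $Y$ is a function of $(s_b)$, and hence of $\sigma$. Under the $j$th measure, $\sigma(0)-\lfloor Y\rfloor\equiv j$ almost surely. The three measures are therefore mutually singular.
\end{proof}

\appendix
\section*{Appendix: why the Gibbs property alone does not give the inequality}
Take model A with $E=\R$, $V(s)=s^2/2$, $d\ge3$ and a Gaussian field. Start from the Gaussian state with tilt zero, and add to the heights the linear function
\[
x\mapsto-t\,x_1\operatorname{sgn}(\xi(e_1)-\xi(0)).
\]
Linear functions are harmonic, so for each $\xi$ the result is again a $\nabla\phi$-Gibbs measure. It has finite second moments, but it is not shift-covariant. Under its joint law,
\[
\bE\bigl[(\xi(e_1)-\xi(0))(\phi(e_1)-\phi(0))\bigr]\to-\infty\qquad\text{as }t\to\infty .
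\]
So the conclusions of Proposition \ref{key} and Lemma \ref{gauss} fail for large $t$. A boundary condition can adapt to the field at one place. The proof of Lemma \ref{trial} shows that it cannot do so at a positive density of places, which is what covariance would require.

\begin{thebibliography}{99}
\bibitem{AGP} A. Adhikari, R. Gheissari and R. Peled. On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces. arXiv:2609.01499 (2026).
\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990), 489--528.
\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. L. Lebowitz. The statistical mechanics of anharmonic lattices. \emph{Bull. Inst. Internat. Statist.} 46 (1975), 393--404.
\bibitem{BCS} S. Buchholz, C. Cotar and F. Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526 (2026).
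\bibitem{CK} C. Cotar and C. K\"ulske. Existence of random gradient states. \emph{Ann. Appl. Probab.} 22 (2012), 1650--1692.
\bibitem{CK2} C. Cotar and C. K\"ulske. Uniqueness of gradient Gibbs measures with disorder. \emph{Probab. Theory Related Fields} 162 (2015), 587--635.
\bibitem{Da} P. Dario. Convergence to the thermodynamic limit for random-field random surfaces. \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{DHP} P. Dario, M. Harel and R. Peled. Random-field random surfaces. \emph{Probab. Theory Related Fields} 186 (2023), 91--158.
\bibitem{EK} A. C. D. van Enter and C. K\"ulske. Nonexistence of random gradient Gibbs measures in continuous interface models in $d=2$. \emph{Ann. Appl. Probab.} 18 (2008), 109--119.
\bibitem{GKRS} D. Galvin, J. Kahn, D. Randall and G. B. Sorkin. Phase coexistence and torpid mixing in the 3-coloring model on $\Z^d$. \emph{SIAM J. Discrete Math.} 29 (2015).
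\bibitem{KO} C. K\"ulske and E. Orlandi. Continuous interfaces with disorder: even strong pinning is too weak in two dimensions. \emph{Stochastic Process. Appl.} 118 (2008), 1973--1981.
\bibitem{MP} A. Magazinov and R. Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50 (2022).
\bibitem{Ma} K. Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. \emph{Ann. Probab.} 24 (1996), 857--866.
\bibitem{Pe} R. Peled. High-dimensional Lipschitz functions are typically flat. \emph{Ann. Probab.} 45 (2017).
\bibitem{SS} M. Schwartz and A. Soffer. Exact inequality for random systems: application to random fields. \emph{Phys. Rev. Lett.} 55 (1985), 2499--2501.
\bibitem{Se} M. Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737 (2024).
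\bibitem{Sh} S. Sheffield. \emph{Random Surfaces}. Ast\'erisque 304 (2005).
\end{thebibliography}

\end{document}
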